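\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\rt}{\mathfrak{a}}
\newcommand{\uU}{\underline{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nxz}{\nabla_{x,z}}

\begin{document}
\title{Almost cubic lifespan for the Water Waves equations\\ with large topography variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
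\maketitle

\begin{abstract}
We study the lifespan of solutions to the Water Waves equations, in horizontal dimension $d=1,2$, over a bottom whose variations are comparable to the depth. Let $\eps$ measure the amplitude of the waves and $\mu$ the shallowness. The existence time known in this setting is of order $1/\eps$; it is due to M\'esognon-Gireau \cite{MG} with surface tension and to Fradin and Melinand \cite{FM} without. We prove that, for every $\delta>0$, sufficiently smooth solutions exist up to the time $\mu^{(d+1)/2}\eps^{-2+\delta}$, with or without surface tension. For fixed $\mu$ this is, up to the loss $\eps^\delta$, the lifespan of an equation with cubic nonlinearity. The data are taken in unweighted Sobolev spaces. The constants depend on the bottom only through the extreme values of the depth, except for pure gravity waves with $d=2$, where the $L^2$ norm of the slope also enters.
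\end{abstract}

\section{Introduction}
We first write down the equations and their dimensionless parameters. We then review the existence times known over an uneven bottom, state our result, and describe the mechanism that carries the solution past the time $1/\eps$.

\subsection{Formulations of the Water Waves problem}
\subsubsection{Craig-Sulem-Zakharov formulation}
An ideal incompressible fluid in irrotational motion fills the region $\{-H_0+b(x)<z<\zeta(t,x)\}$, where $x\in\R^d$ and $d=1,2$. Its velocity is the gradient of a harmonic potential $\Phi$ and is tangent to the bottom. The surface moves with the fluid, and the pressure jump across it is proportional to its mean curvature. Following Zakharov \cite{Z} and Craig and Sulem \cite{CS}, we take as unknowns the elevation $\zeta$ and the trace $\psi$ of $\Phi$ at the surface.

\subsubsection{Dimensionless equations}
Let $\eps$ and $\beta$ be the amplitudes of the surface and of the bottom divided by $H_0$, let $\sqrt\mu$ be the ratio of $H_0$ to the horizontal scale (the same in all directions), and let $B_0$ be the Bond number. The equations are (see \cite{L})
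\begin{equation}\label{ww}
\begin{cases}
\displaystyle \partial_t\zeta-\frac1\mu G_\mu\psi=0,\\[2mm]
\displaystyle \partial_t\psi+\zeta+\frac\eps2|\nabla\psi|^2-\frac{\eps}{\mu}\,\frac{(G_\mu\psi+\eps\mu\nabla\zeta\cdot\nabla\psi)^2}{2(1+\eps^2\mu|\nabla\zeta|^2)}=\frac1{B_0}\nabla\cdot\frac{\nabla\zeta}{\sqrt{1+\eps^2\mu|\nabla\zeta|^2}}.
\end{cases}
\end{equation}
Here $G_\mu\psi=(\partial_z\Phi-\eps\mu\nabla\zeta\cdot\nabla\Phi)_{|z=\eps\zeta}$ is the Dirichlet-Neumann operator, with
$$\mu\Delta\Phi+\partial_z^2\Phi=0\ \text{ for } -1+\beta b<z<\eps\zeta,\qquad \Phi_{|z=\eps\zeta}=\psi,\qquad(\partial_z\Phi-\beta\mu\nabla b\cdot\nabla\Phi)_{|z=-1+\beta b}=0.$$
We set $\sigma=1/(\mu B_0)$. Pure gravity waves correspond to $\sigma=0$, and large topography to $\beta$ of order one.

\subsection{Main result}
Alvarez-Samaniego and Lannes \cite{AL} solved \eqref{ww} up to a time of order $1/\max(\eps,\beta)$, uniformly in $\mu$. The dependence on $\beta$ was removed by Bresch and M\'etivier \cite{BM} for the Shallow Water equations, and then by M\'esognon-Gireau for \eqref{ww}.

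\begin{theorem}[\cite{MG}]\label{old}
Let $\sigma>0$. Smooth data with positive depth which satisfy the Rayleigh-Taylor condition generate a solution of \eqref{ww} on $[0,T_0/\eps]$, where $T_0$ depends on the data, on a Sobolev norm of $b$ and on $\mu B_0$.
\end{theorem}

Fradin and Melinand \cite{FM} have recently reached the same time scale without surface tension, again uniformly in $\mu$.

To our knowledge, longer lifespans for general small data are known only when the bottom is flat or absent. Over a flat bottom, Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved the cubic lifespan $\eps^{-2}$ for gravity waves with $d=1$, and Wang obtained global solutions for localized data with $d=2$ (see \cite{W} and the references there). For non-localized data in infinite depth, see \cite{HuIT,Zh,IPT}. On the torus $\mathbb T^2$, for almost every surface tension, Ionescu and Pusateri \cite{IP} reached $\eps^{-5/3+}$, and Feola, Montalto and Murgante \cite{FMM} reached $\eps^{-2}$. These works use normal forms, which rest on translation invariance and on the structure of the three-wave resonances. Over a large topography momentum is not conserved, so that any three waves with matching time frequencies may resonate. We nevertheless prove the following.

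\begin{theorem}\label{informal}
Let $\sigma\geq0$, $\delta>0$ and $0\le\beta\leq1$. For sufficiently smooth data, and for $\eps\mu^{-d/4}$ small enough, the solution of \eqref{ww} exists on $[0,\mu^{(d+1)/2}\eps^{-2+\delta}]$.
\end{theorem}

The precise statement is Theorem \ref{main}. For fixed $\mu$, it replaces the time $\eps^{-1}$ of \cite{MG,FM} by $\eps^{-2+\delta}$. It gains a power of $\eps$ in every regime $\eps\leq\mu^p$ with $p>(d+1)/2$. In shallower regimes the time $1/\eps$ remains the better bound; see \S\ref{shallow}.

We make no attempt to describe the resonant interactions. The conserved energy controls every Sobolev norm of the low frequencies, however they interact. It therefore suffices to show that almost no energy reaches the high frequencies, and these hardly feel the bottom. There are three frequency ranges, with a different argument in each.
\begin{itemize}
\item Between two small negative powers of $\eps$, losses of derivatives are harmless. Dispersion reduces the effect of the quadratic terms over a time $T$ from $\eps T$ to $\eps T^{1/2}$, even though the low frequency waves are only known to be bounded in $L^2$. This range acts as a barrier.
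\item Above the barrier the solution is so small that it obeys the linearized equations. These are Hamiltonian, and they almost conserve a wave action.
\item Above a large negative power of $\eps$, frequencies change by at most a bounded factor along the rays. This restores the derivatives lost in the first two steps.
\end{itemize}

Several tools are borrowed. Frequency thresholds depending on $\eps$ appear in \cite{IP,FMM}, and Strichartz estimates are used to extend lifespans in \cite{Zh}. For $d=1$ we use the interaction Morawetz method of Planchon and Vega \cite{PV}, in the density-flux form, with translations and division of symbols, developed by Ifrim and Tataru \cite{IT1,IT4}. The decoupling of the linearized system is in the spirit of Taylor \cite{T}, and the third step is a positive commutator argument in the manner of H\"ormander. Estimates of the Dirichlet-Neumann operator which ignore the regularity of the bottom go back to Alazard, Burq and Zuily \cite{ABZ}. To control the rays we use nonlinear Young integration as in \cite{CG}, and a monotonicity argument of Piccinini and Spagnolo \cite{PS}.

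\subsection{Notations}
\subsubsection{Operators and quantities}
We write $D=-i\nabla$, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\tau_yf=f(\cdot+y)$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
$$S_\lambda=\chi(|D|/\lambda),\qquad \Pi_\lambda=1-S_\lambda .$$
We denote by $S^k$ the symbol class $S^k_{1,0}$, by $\Op$ the Weyl quantization, and by $\Psi^k$ the corresponding operators. Homogeneous symbols are tacitly cut off near $\xi=0$. We use the symbolic calculus and the sharp G\aa rding inequality \cite[Chapter 18]{H}: if $e\in S^1$ and $e\leq0$, then $(\Op(e)v,v)_2\leq C|v|_2^2$. Each estimate of this calculus involves finitely many seminorms of the symbols.

\subsubsection{The Dirichlet-Neumann problem}
We shall reduce to $\eps=\mu=1$, with a bottom $z=-h(x)$ such that $0<h_{\min}\leq h\leq h_{\max}$. The Dirichlet-Neumann operator is then written $G=G[\zeta]$, and $G_0=G[0]$. Let
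$$\Omega=\{-h(x)<z<0\},\qquad \cS_a=\R^d\times(-ah_{\min},0).$$
Fix a smooth function $\vartheta(z)$, equal to $1$ near $0$ and supported in $z>-h_{\min}/2$, and let $\rho=\vartheta(z)\zeta(x)$. For small $\zeta$, the map $(x,z)\mapsto(x,z+\rho)$ sends $\Omega$ onto the fluid domain and does not move the bottom. The transported potential $\phi$ satisfies $\phi_{|z=0}=\psi$ and, for all $\varphi\in H^1(\Omega)$,
\begin{equation}\label{var}
\int_\Omega(1+Q)\nxz\phi\cdot\nxz\varphi=(G\psi,\varphi_{|z=0})_2,\qquad
Q=\begin{pmatrix}\partial_z\rho\, I_d&-\nabla\rho\\-{}^t\nabla\rho&\frac{|\nabla\rho|^2-\partial_z\rho}{1+\partial_z\rho}\end{pmatrix}.
\end{equation}

\subsubsection{Functional spaces}
Norms on $\R^d$ are written $|\cdot|_p$ and $|\cdot|_{H^r}$, and $(\cdot,\cdot)_2$ is the scalar product of $L^2$. For $U=(\zeta,\psi)$ we set
$$\|U\|_{r,\mu}=|\langle\sqrt\mu D\rangle^r\zeta|_2+|\langle\sqrt\mu D\rangle^{r-1}\nabla\psi|_2,\qquad\|U\|_r=\|U\|_{r,1},$$
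and $E^r$ is the space defined by the seminorm $\|\cdot\|_r$. We have $\|U\|_{r,\mu}\leq\|U\|_r$ for $\mu\leq1\leq r$. If $U$ has its spectrum in $|\xi|\geq1$, then $\|U\|_r$ is equivalent to $|U|_{H^r}$.

\section{Main result}
In \S\ref{energy} we rescale the equations and record the conserved energy. The linearized equations and the local theory are recalled in \S\ref{RT}. The theorem is stated in \S\ref{statement} and proved in \S\ref{proof}, and \S\ref{shallow} discusses small values of $\mu$.

\subsection{The energy space}\label{energy}
Given a solution of \eqref{ww}, set
\begin{equation}\label{scaling}
\widetilde U(t,x)=\Big(\eps\zeta,\frac{\eps}{\sqrt\mu}\psi\Big)(\sqrt\mu\,t,\sqrt\mu\,x),\qquad h(x)=1-\beta b(\sqrt\mu\,x),\qquad\alpha=\eps\mu^{-d/4}.
\end{equation}
Then $\|\widetilde U(t)\|_r=\alpha\|U(\sqrt\mu t)\|_{r,\mu}$, and $|\nabla h|_2=|\beta\nabla b|_2$ if $d=2$. Dropping the tildes, we obtain
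\begin{equation}\label{eq}
\partial_tU=F(U):=\begin{pmatrix}G\psi\\ \displaystyle-\zeta-\frac12|\nabla\psi|^2+\frac{(G\psi+\nabla\zeta\cdot\nabla\psi)^2}{2(1+|\nabla\zeta|^2)}+\sigma\nabla\cdot\frac{\nabla\zeta}{\sqrt{1+|\nabla\zeta|^2}}\end{pmatrix}.
\end{equation}
This system is Hamiltonian \cite{Z}: one has $F=\mathbb J\nabla\mathcal H$, with $\mathbb J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and the conserved energy
$$\mathcal H=\frac12|\zeta|_2^2+\frac12\int_\Omega(1+Q)\nxz\phi\cdot\nxz\phi+\sigma\int_{\R^d}\big(\sqrt{1+|\nabla\zeta|^2}-1\big).$$
Comparing $\phi$ with the extension of $\psi$ which is constant in $z$ gives $\|\nxz\phi\|_{L^2(\Omega)}\lesssim|\nabla\psi|_2$. The identity $\nabla\psi=\int\partial_z(\vartheta\nabla\phi)\,dz$ gives $|\nabla\psi|_{H^{-1}}\lesssim\|\nxz\phi\|_{L^2(\Omega)}$. Hence, as long as $\|U\|_4$ stays small,
\begin{equation}\label{cons}
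\|U(t)\|_0\lesssim\|U(0)\|_1,
\end{equation}
with a constant depending only on $\sigma$, $h_{\min}$ and $h_{\max}$.

\subsection{The Rayleigh-Taylor condition}\label{RT}
With any path $t\mapsto\uU(t)=(\zeta,\psi)$, not necessarily a solution, we associate
$$w=\frac{G\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2},\quad V=\nabla\psi-w\nabla\zeta,\quad\rt=1+(\partial_t+V\cdot\nabla)w,\quad\mathcal K=\frac{(1+|\nabla\zeta|^2)I_d-\nabla\zeta\otimes\nabla\zeta}{(1+|\nabla\zeta|^2)^{3/2}}.$$
The shape derivative of $G$ is given by Lannes' formula \cite[Chapter 3]{L}:
\begin{equation}\label{shape}
dG(\dot\zeta)\psi=-G(w\dot\zeta)-\nabla\cdot(V\dot\zeta).
\end{equation}
Let $W=(\dot\zeta,\dot\psi)$ solve
\begin{equation}\label{lin}
\partial_tW=dF(\uU)W+g,\qquad g=(g_1,g_2).
\end{equation}
In terms of the good unknown $\dot\varphi=\dot\psi-w\dot\zeta$, formula \eqref{shape} turns \eqref{lin} into
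\begin{equation}\label{good}
\partial_t\dot\zeta+\nabla\cdot(V\dot\zeta)-G\dot\varphi=g_1,\qquad\partial_t\dot\varphi+V\cdot\nabla\dot\varphi+\mathfrak A\dot\zeta=g_2-wg_1,\qquad\mathfrak A=\rt-\sigma\nabla\cdot\mathcal K\nabla.
\end{equation}

For a small solution of \eqref{eq}, Proposition \ref{analytic} gives $|\rt-1|_\infty\lesssim\|U\|_6$. The Rayleigh-Taylor condition $\rt\geq1/2$ is thus automatic here, and so is the positivity of the depth. We only need the following weak form of the local theory \cite[Theorems 4.16 and 9.6]{L}.

\begin{theorem}\label{local}
For every integer $s\geq20$ there is an integer $s'>s$ with the following property. Let $h-1\in H^{s'}$. There are $c=c(s,\sigma,h_{\min},h_{\max})>0$ and $t_0>0$, the latter depending also on $h$, such that every datum with $\|U^0\|_{s'}\leq c$ generates a unique solution of \eqref{eq} in $C([0,t_0];E^s)$.
\end{theorem}

\subsection{Statement of the result}\label{statement}
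\begin{theorem}\label{main}
Let $d\in\{1,2\}$, $0<\delta<1$ and $s_0\geq1$. There is an integer $N=N(\delta,s_0)$ such that, for all $\sigma\geq0$, $R,K>0$ and $0<h_{\min}\leq h_{\max}$, the following holds with some $\alpha_0=\alpha_0(\delta,s_0,\sigma,R,K,h_{\min},h_{\max})>0$.

Let $0<\eps,\mu\leq1$, $0\leq\beta\leq1$ and $1/B_0=\sigma\mu$. Let $b\in H^N(\R^d)$ satisfy
$$h_{\min}\leq1-\beta b\leq h_{\max}.$$
If $d=2$ and $\sigma=0$, assume in addition that
\begin{equation}\label{slope}
|\beta\nabla b|_2\leq K\qquad\text{or}\qquad h_{\max}\leq2h_{\min}.
\end{equation}
If $\|U^0\|_{N,\mu}\leq R$ and $\alpha=\eps\mu^{-d/4}\leq\alpha_0$, then \eqref{ww} has a unique solution $U\in C([0,T_{\eps,\mu}];E^{\max(s_0,20)})$ with datum $U^0$, where
$$T_{\eps,\mu}=\sqrt\mu\,\alpha^{-2+\delta}\geq\mu^{(d+1)/2}\eps^{-2+\delta}.$$
Moreover $\|U(t)\|_{s_0,\mu}\leq\alpha^{-\delta}$ on this interval.
\end{theorem}

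The norm $|b|_{H^N}$ appears in no constant. The regularity of $b$ only serves to quote \eqref{shape} and Theorem \ref{local}. When $d=1$ or $\sigma>0$, the bottom may therefore be arbitrarily steep, oscillate arbitrarily fast, and be uneven over an arbitrarily large region. No value of $\sigma$ is excluded. On the other hand, $N$ tends to infinity as $\delta\to0$, and we do not reach the endpoint $\delta=0$.

\subsection{Proof of Theorem \ref{main}}\label{proof}
We work with \eqref{eq}, and set
$$T=\alpha^{-2+\delta},\qquad\eta=\alpha^{1-\delta/4},\qquad\theta=\eta T^{1/2}=\alpha^{\delta/4}.$$
The other parameters are chosen in the following order.
\begin{enumerate}
\item Let $C_0\geq1$ be the numerical exponent in \eqref{rec} below, which is independent of all these choices. Set $\kappa_1=\delta/(32C_0)$ and $L=\lceil1+2/\kappa_1\rceil$.
\item Let $s\geq\max(s_0,20)$ be an integer, large enough in terms of $L$ for Lemmas \ref{scalar}, \ref{escape} and \ref{linear}. Let $s'$ be given by Theorem \ref{local}.
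\item Set $\kappa_0=\min(\kappa_1/2,\delta/(8s'))$, $M=4s'+8$ and $N=\lceil4+4M/\kappa_0\rceil$.
\end{enumerate}
The frequency thresholds are
$$\lambda_0=\alpha^{-\kappa_0},\qquad\lambda_1=\alpha^{-\kappa_1},\qquad\lambda_2=\alpha^{-8}.$$
Implicit constants may depend on $\delta,s_0,\sigma,R,K,h_{\min},h_{\max}$, and $\alpha$ is always small in terms of these quantities. The theorem will follow from an a priori estimate.

\begin{proposition}\label{key}
Let $U\in C(I;E^s)$ solve \eqref{eq} on $I=[0,t_1]\subset[0,T]$, with $\|U(0)\|_N\leq R\alpha$ and
\begin{equation}\label{boot}
\sup_I\|U\|_s\leq\eta,\qquad\sup_I\|\Pi_{\lambda_1}U\|_4\leq\alpha^M.
\end{equation}
Then
\begin{equation}\label{better}
\sup_I\|U\|_{s'}\lesssim\alpha^{1-\delta/8},\qquad\sup_I\|\Pi_{\lambda_1}U\|_4\lesssim\alpha^{M+1}.
\end{equation}
\end{proposition}

We show in \S\ref{barrier} that $U$ is of size $\alpha^{2M-5}$ between the frequencies $\lambda_0$ and $\lambda_1$. In \S\ref{linsec} we prove two estimates for the linearized equations, and in \S\ref{end} we apply them above $\lambda_1$ and above $\lambda_2$. Until the end of the proof of the proposition, $U$ satisfies its assumptions.

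\subsubsection{The frequency barrier}\label{barrier}
Let $J=1+3\lceil64M/\delta\rceil$ and $\Gamma=\lambda_0^{1/(2J)}$. Since $\Gamma$ is a negative power of $\alpha$, we may assume $\Gamma\geq4$. For $0\leq j\leq J$ we define
$$a_j=\lambda_0\Gamma^{-j}\geq\lambda_0^{1/2},\qquad b_j=\lambda_1\Gamma^j\leq\lambda_1^{3/2},\qquad P_j=S_{b_j}-S_{a_j}=S_{b_j}\Pi_{a_j},$$
so that $P_jP_{j+1}=P_j$. With $\omega(\xi)=(1+\sigma|\xi|^2)^{1/2}$ and $\Lambda(\xi)=|\xi|^{1/2}\omega(\xi)$, we put
$$u_j=P_j\big(\omega(D)\zeta+i|D|^{1/2}\psi\big),\qquad f_j=(\partial_t+i\Lambda(D))u_j.$$
The choice of $N$ ensures that $|u_j(0)|_2\lesssim\alpha^{2M}$.

In this part, $A\preceq B$ means $A\lesssim\lambda_1^pB$ for a \emph{numerical} exponent $p$, and $\|\cdot\|_{L^r}$ is the norm of $L^r(I\times\R^d)$. A smooth function $n$ on $\R^k$, $k\leq4$, is called \emph{admissible} if it is supported in a ball of radius $\preceq1$ and if each of its derivatives is $\preceq1$, with an exponent depending only on the order. Then
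\begin{equation}\label{adm}
n(\xi)=\int e^{iy\cdot\xi}\,\check n(y)\,dy,\qquad\int\langle y\rangle|\check n(y)|\,dy\preceq1.
\end{equation}
A linear or multilinear operator with admissible symbol is thus a superposition of products of translates of its arguments, with total mass $\preceq1$.

\begin{lemma}\label{band}
Let $j<J$ and $U^*=(\zeta^*,\psi^*)=U-\frac12P_{j+1}U$. Then
\begin{equation}\label{source}
f_j=\sum_qP_j\big(K_q(q,u_{j+1})+K'_q(q,\overline{u_{j+1}})\big)+r_j,\qquad|r_j|_2\preceq\eta^2|u_{j+1}|_2+\alpha^{2M}.
\end{equation}
Here $q$ runs over the real functions $\zeta^*$, $G_0\psi^*$, $\partial_l\psi^*$ $(1\leq l\leq d)$, which satisfy $\|q\|_{L^2}\lesssim\theta$. The operator $K_q$ is given by
$$\widehat{K_q(q,u)}(\xi)=(2\pi)^{-d}\int k_q(\xi,\xi')\hat q(\xi-\xi')\hat u(\xi')\,d\xi',$$
and likewise $K_q'$. The symbols $k_q,k_q'$ are finite sums of products $A(\xi)B(\xi')$ of symbols of order at most $2$, smooth away from the origin, and
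\begin{equation}\label{null}
\operatorname{Re}k_q(\xi,\xi)=0.
\end{equation}
\end{lemma}

\begin{proof}
Write $U=U^-+U^\circ+U^+$ with $U^-=S_{a_{j+1}}U$, $U^\circ=P_{j+1}U$ and $U^+=\Pi_{b_{j+1}}U$. By \eqref{boot} and Proposition \ref{analytic}, we have in $H^2$
\begin{equation}\label{out1}
F(U^-+U^+)=F(U^-)+dF(U^-)U^++O(\alpha^{2M}).
\end{equation}
Proposition \ref{sep}, with $m$ large, gives in $H^2$
\begin{equation}\label{out2}
\Pi_{a_j}F(U^-)=O(\alpha^{2M}),\qquad S_{b_j}dF(U^-)U^+=O(\alpha^{2M}).
\end{equation}
Hence $P_jF(U-U^\circ)=O(\alpha^{2M})$. Let $F=F_1+F_2+F_{\geq3}$ be the Taylor expansion at $0$. Since $F_2$ is quadratic,
$$F(U)-F(U-U^\circ)=F_1U^\circ+dF_2(U^*)U^\circ+O(\eta^2\|U^\circ\|_4)\quad\text{in }H^2,$$
and $\|U^\circ\|_4\preceq|u_{j+1}|_2$. We have $F_1U^\circ=(G_0\psi^\circ,-\omega(D)^2\zeta^\circ)$ and, by \eqref{shape},
$$dF_2(U^*)U^\circ=\begin{pmatrix}-G_0(\zeta^\circ G_0\psi^*+\zeta^*G_0\psi^\circ)-\nabla\cdot(\zeta^\circ\nabla\psi^*+\zeta^*\nabla\psi^\circ)\\-\nabla\psi^*\cdot\nabla\psi^\circ+G_0\psi^*\,G_0\psi^\circ\end{pmatrix}.$$
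By Proposition \ref{pdo}(1), we may replace $P_jG_0$ by $P_j|D|$ and $G_0\psi^\circ$ by $|D|\psi^\circ$, at the cost of $O(\alpha^{2M})$. We then substitute $\zeta^\circ=\omega(D)^{-1}\operatorname{Re}u_{j+1}$ and $\psi^\circ=|D|^{-1/2}\operatorname{Im}u_{j+1}$. This gives \eqref{source}, with
$$k_{\zeta^*}=\omega(\xi)\frac{\xi\cdot\xi'-|\xi||\xi'|}{2i|\xi'|^{1/2}},\qquad k_{G_0\psi^*}=\frac{|\xi|^{1/2}|\xi'|^{1/2}}2-\frac{\omega(\xi)|\xi|}{2\omega(\xi')},\qquad k_{\partial_l\psi^*}=-\frac i2\Big(\frac{\omega(\xi)}{\omega(\xi')}\xi_l+\frac{|\xi|^{1/2}}{|\xi'|^{1/2}}\xi_l'\Big).$$
These symbols satisfy \eqref{null}.
\end{proof}

\begin{lemma}\label{small}
One has $\sup_I\|P_1U\|_4\lesssim\alpha^{2M-5}$.
\end{lemma}

\begin{proof}
We shall define quantities $\cN_j\geq\sup_I|u_j|_2$ such that $\cN_J\lesssim1$ and
\begin{equation}\label{rec}
\cN_j\lesssim\lambda_1^{C_0}\big(\theta^{1/4}\cN_{j+3}+\alpha^{2M-3}\big),\qquad j\leq J-3,
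\end{equation}
with a numerical constant $C_0$. Since $\lambda_1^{C_0}\theta^{1/4}=\alpha^{\delta/32}$, iterating $(J-1)/3$ times gives $\cN_1\lesssim\alpha^{2M-4}$. The lemma follows, because $\|P_1U\|_4\lesssim\lambda_1^6\cN_1$.

We use that, as a function of $r=|\xi|$, and for $r$ large in terms of $\sigma$,
\begin{equation}\label{curv}
\Lambda'(r)\gtrsim r^{-1/2},\qquad|\Lambda''(r)|\gtrsim r^{-3/2}.
\end{equation}

\medskip\noindent\textbf{The case $d=2$.}
Let $\cN_j=\sup_I|u_j|_2+\|u_j\|_{L^4}$. Then $\cN_j\preceq\cN_{j+1}$ and $\cN_J\lesssim\eta T^{1/4}\leq1$. By \eqref{curv}, the Hessian of $\Lambda$ is nondegenerate on the support of $P_{j+1}$. Stationary phase on each dyadic shell shows that $e^{-it\Lambda(D)}P_{j+1}^2$ maps $L^1$ to $L^\infty$ with norm $\preceq|t|^{-1}$. The Strichartz estimates \cite{KT} for the pairs $(\infty,2)$ and $(4,4)$ follow:
$$\cN_j\preceq|u_j(0)|_2+\|f_j-r_j\|_{L^{4/3}}+\int_I|r_j|_2\,dt.$$
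By \eqref{adm} and H\"older's inequality, $\|f_j-r_j\|_{L^{4/3}}\preceq\sum_q\|q\|_{L^2}\|u_{j+1}\|_{L^4}$. Thus $\cN_j\preceq\theta\cN_{j+1}+\alpha^{2M-2}$, which implies \eqref{rec}.

\medskip\noindent\textbf{The case $d=1$.}
Strichartz estimates are now too weak, and we use \eqref{null}. Let $P_j^\pm=P_j\mathbf 1_{\pm D>0}$, and let $u_j^\pm$ and $f_j^\pm$ be the parts of $u_j$ and $f_j$ with positive and negative frequencies. Define
$$\cN_j^2=\sup_I|u_j|_2^2+\max_{\iota,\iota'\in\{+,-\}}\ \sup_{y\in\R}\big\|\partial_x\big(u_j^\iota\,\overline{\tau_yu_j^{\iota'}}\big)\big\|_{L^2}.$$
Then $\cN_J^2\lesssim\eta^2T^{1/2}\leq1$, and $\cN_j\preceq\cN_{j+1}$ by \eqref{adm}. Moreover
\begin{equation}\label{cheap}
\|u_j^+\,\tau_yu_j^-\|_{L^2}\leq\cN_j^2,\qquad\|u_j^\pm\|_{L^8}\lesssim\cN_j.
\end{equation}
The first bound holds because $u_j^+\overline{\tau_yu_j^-}$ has its spectrum in $\xi\geq1$. The second follows from the inequality $|\varrho|_4^2\lesssim|\varrho|_1|\partial_x\varrho|_2$ with $\varrho=|u_j^\pm|^2$.

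\medskip\noindent\textit{- Control of the source terms.}
For a function $\Theta(t,x)$, let $[\Theta]=\|\Theta\|_{L^\infty}+\|\partial_x\Theta\|_{L^4}$. Let $\mathcal E_j=\theta\cN_j^2+\alpha^{2M-2}\cN_j$. We claim that
\begin{equation}\label{claim}
\Big|\int_I\!\int_\R\Theta\,\big(f_j^\iota\,\overline{\tau_yu_j^\iota}+u_j^\iota\,\overline{\tau_yf_j^\iota}\big)\Big|\preceq\langle y\rangle[\Theta]\,\mathcal E_{j+2}.
\end{equation}
Take $\iota=+$, the other case being symmetric. Insert \eqref{source}, and split $u_{j+1}=u_{j+1}^++u_{j+1}^-$. The remainder $r_j$ is acceptable, since $\eta^2T\leq\theta$. The terms containing $u_{j+1}^-$ or its conjugate are $\preceq\|\Theta\|_{L^\infty}\|q\|_{L^2}\cN_{j+1}^2$, by \eqref{adm} and the first bound in \eqref{cheap}.

Consider next $P_j^+K_q'(q,\overline{u_{j+1}^+})$. Only the frequencies of $q$ in $[a_j,4b_{j+1}]$ contribute, and $P_{j+2}=1$ there. We may therefore replace $q$ by a sum of admissible multipliers applied to $u_{j+2}^+$ and $\overline{u_{j+2}^-}$. The error, due to $G_0-|D|$, is $O(\alpha^{2M})$ and is treated like $r_j$. The products of translates of $\overline{u_{j+2}^-}$ and $\overline{u_{j+1}^+}$ are estimated by \eqref{cheap}. For those of $u_{j+2}^+$ and $\overline{u_{j+1}^+}$, we write $P_j^+=(P_j^+\partial_x^{-1})\partial_x$ and use the definition of $\cN_{j+2}$. In both cases the $L^2$ norm is $\preceq\cN_{j+2}^2$. This suffices, since the remaining factor satisfies $\|u_j\|_{L^2}\lesssim\theta$.

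There remains $P_j^+K_q(q,v)$ with $v=u_{j+1}^+$, for which we treat the two terms of \eqref{claim} together. Since $q$ is real, their sum is a trilinear operator applied to $(q,v,\overline{\tau_yv})$. At the frequencies $(\varkappa,\xi_1,-\xi_2)$ its symbol is $m_1+e^{iy\varkappa}m_2$, with the admissible functions
\begin{align*}
m_1&=P_j^+(\xi_1+\varkappa)\,k_q(\xi_1+\varkappa,\xi_1)\,P_{j+2}^+(\xi_1)\,P_j^+(\xi_2),\\
m_2&=P_j^+(\xi_2-\varkappa)\,\overline{k_q(\xi_2-\varkappa,\xi_2)}\,P_{j+2}^+(\xi_2)\,P_j^+(\xi_1).
\end{align*}
By \eqref{null}, $m_1+m_2$ vanishes when $\varkappa=0$ and $\xi_1=\xi_2$. Taylor's formula, followed by a cutoff, gives admissible $n_1,n_2$ such that
$$m_1+e^{iy\varkappa}m_2=(\xi_1-\xi_2)n_1+\varkappa\Big(n_2+im_2\int_0^ye^{iy'\varkappa}dy'\Big).$$
The contribution to \eqref{claim} is thus a superposition, with mass $\preceq\langle y\rangle$, of integrals $\iint\Theta\tilde q\,\partial_x\varrho$ and $\iint\Theta\varrho\,\partial_x\tilde q$. Here $\tilde q$ is a translate of $q$ and $\varrho=\tau_{y_1}v\,\overline{\tau_{y_2}v}$. After an integration by parts in the second integral, both are bounded by
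$$\|q\|_{L^2}\big(\|\Theta\|_{L^\infty}\|\partial_x\varrho\|_{L^2}+\|\partial_x\Theta\|_{L^4}\|v\|_{L^8}^2\big)\lesssim\theta[\Theta]\cN_{j+1}^2.$$
This proves \eqref{claim}. Taking $y=0$, and for $\Theta$ the indicator function of a time interval, we get
\begin{equation}\label{mass}
\sup_I|u_j|_2^2\preceq\mathcal E_{j+2}.
\end{equation}

\noindent\textit{- Control of the bilinear norms.}
Fix $\iota,\iota',y$, and let $v=u_{j+1}^\iota$ and $v'=\tau_yu_{j+1}^{\iota'}$. For $\xi,\xi'$ of the same sign, let
$$c(\xi,\xi')=\frac{\Lambda(\xi)-\Lambda(\xi')}{\xi-\xi'}=\int_0^1\Lambda'(r\xi+(1-r)\xi')\,dr.$$
There is an admissible function $n$ on $\R^4$ such that, on the hyperplane $\xi_1-\xi_2+\xi_3-\xi_4=0$,
\begin{equation}\label{division}
n\cdot\big(c(\xi_1,\xi_4)-c(\xi_2,\xi_3)\big)=(\xi_1-\xi_2)^2P_j^\iota(\xi_1)P_j^{\iota'}(\xi_2)P_j^{\iota'}(\xi_3)P_j^\iota(\xi_4).
\end{equation}
Indeed, if $\iota\neq\iota'$, the two velocities have opposite signs and \eqref{curv} allows us to divide. If $\iota=\iota'$, their difference on the hyperplane equals
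$$(\xi_1-\xi_2)\int_0^1\!\!\int_0^1\Lambda''\big(r'(r\xi_1+(1-r)\xi_4)+(1-r')(r\xi_2+(1-r)\xi_3)\big)\,dr\,dr',$$
and \eqref{curv} allows us to divide by this integral.

Write $n=\int e^{i(y_1\xi_1-y_2\xi_2+y_3\xi_3-y_4\xi_4)}\check n(\mathbf y)\,d\mathbf y$. Set $\varrho=\tau_{y_1}v\,\overline{\tau_{y_4}v}$ and $\varrho'=\tau_{y_3}v'\,\overline{\tau_{y_2}v'}$, and define
$$\mathcal I(t)=\int\check n(\mathbf y)\iint_{x'<x}\varrho(t,x)\varrho'(t,x')\,dx'\,dx\,d\mathbf y.$$
We have $\partial_t\varrho+\partial_x\mathcal J=\Sigma$. Here $\mathcal J$ is obtained by inserting the symbol $c(\xi_1,\xi_4)$ in the product $\varrho$, and $\Sigma$ is a translate of the bracket in \eqref{claim}, with index $j+1$ and shift $y_4-y_1$. In the same way $\partial_t\varrho'+\partial_x\mathcal J'=\Sigma'$. Therefore
$$\frac{d\mathcal I}{dt}=\int\check n\int_\R(\mathcal J\varrho'-\varrho\mathcal J')\,dx\,d\mathbf y+\int\check n\int_\R(\Theta'\Sigma+\Theta\Sigma')\,dx\,d\mathbf y,$$
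with $\Theta'=\int_{-\infty}^x\varrho'$ and $\Theta=\int_x^\infty\varrho$. By \eqref{division} and Plancherel's formula, the first term is exactly $|\partial_x(u_j^\iota\overline{\tau_yu_j^{\iota'}})|_2^2$. By \eqref{cheap}, $[\Theta]+[\Theta']\lesssim\cN_{j+1}^2$. Also $|\mathcal I|\preceq|u_{j+1}|_2^4$. We integrate over $I$ and use \eqref{claim} and \eqref{mass}, which gives
$$\cN_j^4\preceq\cN_{j+3}^2\,\mathcal E_{j+3}=\theta\cN_{j+3}^4+\alpha^{2M-2}\cN_{j+3}^3\lesssim\theta\cN_{j+3}^4+\theta^{-3}\alpha^{4(2M-2)}.$$
This implies \eqref{rec}.
\end{proof}

\subsubsection{The linearized equations}\label{linsec}
In this part $\uU=S_\nu U$ for some $\nu\geq1$, and $\zeta,w,V,\rt,\mathcal K,G$ are associated with $\uU$ as in \S\ref{RT}. All bounds are uniform in $\nu$. Proposition \ref{analytic} and \eqref{eq} give $\|\partial_t^kU\|_{s-2k}\lesssim\eta$ for $s-2k\geq2$. Hence
\begin{equation}\label{coef}
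|\partial_{t,x}^k(\zeta,w,V,\rt-1)|_\infty\lesssim\eta\qquad\text{if }2k+8\leq s.
\end{equation}
When we say that an operator belongs to $\Psi^k$, we mean that those seminorms of its symbol, and of the time derivatives of its symbol, which are used in the argument are bounded uniformly in $t,\nu,\alpha$. We perform a number of operations which depends only on $L$. These bounds therefore follow from \eqref{coef} if $s$ is large in terms of $L$.

An operator is called \emph{negligible} if it is uniformly bounded from $H^{-L}$ to $H^L$. Let
$$\mathfrak g=\big((1+|\nabla\zeta|^2)|\xi|^2-(\nabla\zeta\cdot\xi)^2\big)^{1/2},\qquad\mathfrak h=V\cdot\xi+(\sigma\mathfrak g\,\mathcal K\xi\cdot\xi)^{1/2}.$$
We first reduce \eqref{lin} to a scalar equation with a symmetric generator. The quantity $|v|_2^2$ below is the wave action.

\begin{lemma}\label{scalar}
There are a row $\mathcal B$ and columns $\mathcal C,\mathcal C'$ of operators in $\Psi^{1/4}$, a symmetric operator $H\in\Op(\mathfrak h)+\Psi^{1/2}$, and negligible operators $\mathcal R,\mathcal R'$ with the following property. For every real solution $W$ of \eqref{lin}, the function $v=\mathcal BW$ satisfies
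\begin{equation}\label{scal}
\partial_tv+iHv=\mathcal Bg+\mathcal RW,\qquad W=\mathcal Cv+\mathcal C'\bar v+\mathcal R'W.
\end{equation}
\end{lemma}

\begin{proof}
We write $\equiv$ for equality modulo operators bounded from $H^{-L'}$ to $H^{L'}$. We start with $L'$ large enough that all errors are still negligible after the finitely many compositions and time derivatives below. By Proposition \ref{pdo}(2), we may replace $G$ in \eqref{good} by a symmetric operator $\cG\in\Psi^1$ with principal symbol $\mathfrak g$; the difference $G-\cG$ is never differentiated. Let $\cD=V\cdot\nabla$.

For any operator $\cZ(t)$, the function $u=\dot\varphi-\cZ\dot\zeta$ then satisfies
$$\partial_tu+\cM u=-\operatorname{Ric}(\cZ)\dot\zeta+(g_2-wg_1-\cZ g_1),$$
where
$$\cM=\cD+\cZ\cG,\qquad\operatorname{Ric}(\cZ)=\partial_t\cZ+\cD\cZ+\cZ\cD^*+\cZ\cG\cZ+\mathfrak A.$$

\noindent\textit{- The Riccati equation.} Let $y_0=(\rt/\mathfrak g)^{1/2}$ if $\sigma=0$, and $y_0=(\sigma\mathcal K\xi\cdot\xi/\mathfrak g)^{1/2}$ if $\sigma>0$. This symbol is positive, even in $\xi$, and elliptic of order $\ell=-1/2$ or $\ell=1/2$ respectively. The operator $\cD\cZ+\cZ\cD^*=[\cD,\cZ]-\cZ(\nabla\cdot V)$ has the same order as $\cZ$. Hence $\operatorname{Ric}(i\Op(y_0))$ has order $-1/2$ if $\sigma=0$, and order $1$ if $\sigma>0$.

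We start from $\cZ=i\Op(y_0)$. If $\operatorname{Ric}(\cZ)$ has symbol $r$, we subtract $\Op(r/(2iy_0\mathfrak g))$ from $\cZ$. As $y_0\mathfrak g$ is elliptic of order at least $1/2$, this lowers the order of $\operatorname{Ric}(\cZ)$ by at least $1/2$. After finitely many steps, $\operatorname{Ric}(\cZ)\equiv0$. The total correction has order $-1$ if $\sigma=0$ and $-1/2$ if $\sigma>0$. In both cases $\cM\in i\Op(\mathfrak h)+\Psi^{1/2}$.

\smallskip\noindent\textit{- Symmetrization.} We have $\operatorname{Ric}(\cZ^*)=\operatorname{Ric}(\cZ)^*\equiv0$. Subtracting the two equations, we see that the symmetric operator $\cY=(\cZ-\cZ^*)/(2i)$, whose principal symbol is $y_0$, satisfies
\begin{equation}\label{lyap}
\partial_t\cY+\cM\cY+\cY\cM^*\equiv0.
\end{equation}
With $\cT_0=\Op(y_0^{-1/2})$ we have $\cT_0\cY\cT_0=1+\mathcal P$, where $\mathcal P\in\Psi^{-1/2}$ is symmetric. We multiply $\cT_0$ on the left by a Taylor polynomial of $(1+\mathcal P)^{-1/2}$ of high degree. This gives an elliptic operator $\cT\in\Psi^{-\ell/2}$ such that $\cT\cY\cT^*-1$ is a pseudo-differential operator of very negative order. In particular $\cY\cT^*$ is a two-sided parametrix of $\cT$.

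Set $v=\cT u$, which defines $\mathcal B$. Then $v$ satisfies the first equation of \eqref{scal} with $H$ replaced by $H_1=i(\partial_t\cT-\cT\cM)\cY\cT^*$. By \eqref{lyap},
$$-i(H_1-H_1^*)\equiv\partial_t(\cT\cY\cT^*)\equiv0.$$
We may thus take $H=(H_1+H_1^*)/2$. Since $\cM$ has order at most $3/2$, conjugation by $\cT$ changes it by an element of $\Psi^{1/2}$. Hence $H\in\Op(\mathfrak h)+\Psi^{1/2}$.

\smallskip\noindent\textit{- Inversion.} Since $W$ is real, $u-\bar u=(\overline\cZ-\cZ)\dot\zeta$, where $\overline\cZ f=\overline{\cZ\bar f}$. This operator is elliptic, with principal symbol $-2iy_0$. We recover $u$ from $v$ by means of $\cY\cT^*$, then $\dot\zeta$ by a parametrix, and finally $\dot\psi=u+\cZ\dot\zeta+w\dot\zeta$. All the resulting operators have order at most $|\ell|/2=1/4$.
\end{proof}

The next lemma says that the frequency changes by a bounded factor along the rays of $\mathfrak h$. We write $\{\mathfrak h,p\}=\nabla_\xi\mathfrak h\cdot\nabla_xp-\nabla_x\mathfrak h\cdot\nabla_\xi p$.

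\begin{lemma}\label{escape}
There is a real symbol $p(t,x,\xi)$ such that $p$ and $\partial_tp+\{\mathfrak h,p\}$ are bounded in $S^1$ and, for $t\in I$ and $|\xi|\geq\lambda_2$,
$$|\xi|/2\leq p\leq2|\xi|,\qquad|\partial_tp+\{\mathfrak h,p\}|\leq p/T.$$
\end{lemma}

\begin{proof}
If $\sigma>0$, take $p=(\mathfrak h/\sqrt\sigma)^{2/3}$ for $|\xi|\geq1$. Then $\{\mathfrak h,p\}=0$. Since $\mathfrak g$ and $\mathcal K$ are even functions of $\nabla\zeta$, \eqref{coef} gives $|\partial_tp|\lesssim(\eta^2+\eta|\xi|^{-1/2})p$. For $|\xi|\geq\lambda_2$, this is at most $p/T$.

If $\sigma=0$, then $\mathfrak h=V\cdot\xi$. Let $X(t,x)$ be the flow of $V$, and define $p$ by $p(t,X(t,x),\xi)=|{}^t\partial_xX(t,x)\,\xi|$. This symbol is constant along the Hamiltonian flow of $\mathfrak h$. It remains to prove that, for a fixed $k$,
\begin{equation}\label{flow}
\sup_I|\partial_xX-I_d|_{W^{k-1,\infty}}\lesssim\alpha^{\delta/8}.
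\end{equation}
Up to $O(\eta^2)$ in $W^{k+1,\infty}$, the field $V$ equals $S_\nu\nabla\psi$, where $\psi$ is the second component of $U$. By Proposition \ref{drift}, on an interval $[t',t]\subset I$ of length $\tau$,
$$\Big|\int_{t'}^tV\Big|_{W^{k+1,\infty}}\lesssim\min\big(\eta\tau,\ \eta+\eta\tau^{1/2}+\eta^2\tau\big)\lesssim\eta\tau^\gamma,\qquad\gamma=\frac12+\frac\delta{16}.$$
We have used $\eta\tau^{1/2}\leq1$. Note that $\eta T^\gamma\leq\alpha^{\delta/8}$.

For fixed $x$, the jet $Y=(X,\partial_xX,\dots,\partial_x^kX)$ solves an ordinary differential equation $Y'=\mathcal V(t,Y)$. The field $\mathcal V$ is linear in the derivatives of $V$ of order at most $k$, evaluated at $X$, and its coefficients are polynomials in the other components of $Y$. We cut these polynomials off outside a unit neighbourhood of $(I_d,0,\dots,0)$. Then $|\int_{t'}^t\mathcal V(r,\cdot)\,dr|_{W^{1,\infty}}\leq C\eta\tau^\gamma$.

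Let $A$ be the $C^\gamma(I)$ seminorm of the solution $Y$ of the truncated equation, and let $\Xi(t',t)=\int_{t'}^t\mathcal V(r,Y(t'))\,dr$. If $t''$ is the midpoint of $[t',t]$, then
$$|\Xi(t',t)-\Xi(t',t'')-\Xi(t'',t)|\leq C\eta A\tau^{2\gamma}.$$
The sums of $\Xi$ over the dyadic partitions of $[t',t]$ converge to $Y(t)-Y(t')$. Therefore
$$|Y(t)-Y(t')|\leq C\eta\tau^\gamma+C\eta A\tau^{2\gamma}\sum_{i\geq0}2^{i(1-2\gamma)}.$$
Since $2\gamma>1$, we get $A\lesssim\eta+\alpha^{\delta/8}A$, so that $A\lesssim\eta$. Thus $|Y(t)-Y(0)|\lesssim\alpha^{\delta/8}$. The truncation is never active, and \eqref{flow} follows.
\end{proof}

\begin{lemma}\label{linear}
Let $W\in C^1(I;H^4)$ be a real solution of \eqref{lin}.

(1) If $W$ has its spectrum in $|\xi|\geq\lambda_1$, then
$$\sup_I|W|_{H^{-1}}\lesssim|W(0)|_{H^1}+T\sup_I|g|_{H^1}.$$

(2) There is a numerical constant $C_1$ such that, for all $\lambda\geq\lambda_2$,
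$$\sup_I|\Pi_{C_1\lambda}W|_{H^{-1}}\lesssim|W(0)|_{H^1}+T\sup_I|\Pi_\lambda g|_{H^1}+\lambda^{-9}\sup_I\big(|W|_{H^1}+|g|_{H^1}\big).$$
\end{lemma}

\begin{proof}
Let $v=\mathcal BW$ and $f=\mathcal Bg+\mathcal RW$.

(1) We have $|W|_{H^{-L}}\leq\lambda_1^{1-L}|W|_{H^{-1}}\leq\alpha^2|W|_{H^{-1}}$. The second identity in \eqref{scal} then gives $|W|_{H^{-1}}\lesssim|v|_2$. Since $H$ is symmetric,
$$\sup_I|v|_2\leq|v(0)|_2+\int_I|f|_2\lesssim|W(0)|_{H^1}+T\sup_I|g|_{H^1}+T\alpha^2\sup_I|v|_2.$$
The last term is absorbed, because $T\alpha^2=\alpha^\delta$.

(2) Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,8]$ and to $1$ on $[9,\infty)$. For $\lambda'\geq4\lambda$, set
$$\varrho=\chi_0\big(e^{-t/T}p/\lambda'\big),\qquad\mathcal X=\Op(\varrho),\qquad \varrho_1=\partial_t\varrho+\{\mathfrak h,\varrho\}.$$
By Lemma \ref{escape}, $\varrho$ vanishes for $|\xi|\leq4\lambda'$ and equals $1$ for $|\xi|\geq50\lambda'$. The same lemma shows that $\varrho_1\leq0$, and that $\sqrt{\lambda'}\varrho$ and $\sqrt{\lambda'}\varrho_1$ are bounded in $S^{1/2}$. As $\mathfrak h$ has order at most $3/2$, the symbolic calculus gives
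$$\mathcal X\big(\partial_t\mathcal X+i[H,\mathcal X]\big)=\Op(\varrho\varrho_1)+O_{L^2\to L^2}(\lambda'^{-1/2}).$$
The sharp G\aa rding inequality, applied to $\sqrt{\lambda'}\varrho\varrho_1$, gives $\Op(\varrho\varrho_1)\leq C\lambda'^{-1/2}$.

The function $v'=\Pi_{\lambda'}v$ solves $\partial_tv'+iHv'=\Pi_{\lambda'}f+i[H,\Pi_{\lambda'}]v$. The operators $\mathcal X[H,\Pi_{\lambda'}]$ and $\Pi_{100\lambda'}(1-\mathcal X\Pi_{\lambda'})$ are $O(\lambda^{-10})$ on $L^2$, because the supports of the symbols involved are separated. Hence
$$\frac d{dt}|\mathcal Xv'|_2^2\leq C\lambda^{-1/2}|v'|_2^2+C\big(|\Pi_{\lambda'}f|_2+\lambda^{-10}|v|_2\big)|\mathcal Xv'|_2.$$
For the same reason,
$$|\Pi_{\lambda'}f|_2\lesssim|\Pi_\lambda g|_{H^1}+\lambda^{-10}\big(|g|_{H^1}+|W|_{H^1}\big).$$
Denote by $\mathcal A$ the right hand side of the estimate in (2). Since $T\leq\lambda^{1/4}$, we obtain
$$\sup_I|\Pi_{100\lambda'}v|_2\lesssim\lambda^{-1/8}\sup_I|\Pi_{\lambda'}v|_2+\mathcal A.$$
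We iterate $72$ times, starting from $\lambda'=4\lambda$. This gives $\sup_I|\Pi_{C_1\lambda/4}v|_2\lesssim\mathcal A$ with $C_1=16\cdot100^{72}$. The second identity in \eqref{scal} concludes the proof.
\end{proof}

\subsubsection{End of the proof}\label{end}
\begin{proof}[Proof of Proposition \ref{key}]
\textit{- Frequencies above $\lambda_1$.} We use the decomposition $U=U^-+U^\circ+U^+$ from the proof of Lemma \ref{band}, with $j=0$. By Lemma \ref{small}, $\|U^\circ\|_4\lesssim\alpha^{2M-5}$. Let $W=\Pi_{\lambda_1}U=U^++\Pi_{\lambda_1}U^\circ$. By \eqref{out1} and \eqref{out2}, we have in $H^2$
$$\partial_tW=\Pi_{\lambda_1}F(U)=dF(U^-)U^++O(\alpha^{2M-5})=dF(U^-)W+O(\alpha^{2M-5}).$$
Also $|W(0)|_{H^1}\lesssim\alpha^{2M}$. Lemma \ref{linear}(1) gives $\sup_I|W|_{H^{-1}}\lesssim\alpha^{2M-7}$. By interpolation, and since $M\geq13$,
$$\|W\|_4\lesssim|W|_{H^{-1}}^{3/4}|W|_{H^{19}}^{1/4}\lesssim\alpha^{(6M-21)/4}\leq\alpha^{M+1}.$$
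This is the second bound in \eqref{better}. Since $\Pi_{\lambda_0}=P_0+\Pi_{\lambda_1}$, we have also proved that
\begin{equation}\label{tail}
\sup_I|\Pi_{\lambda_0}U|_{H^{-1}}\lesssim\alpha^{2M-7}.
\end{equation}

\noindent\textit{- Frequencies above $\lambda_2$.} Assume that $\sup_I\|U\|_r\leq\eta$ for an integer $r$ with $s\leq r<s'$. This holds for $r=s$. Given $\lambda\geq\lambda_2$, let
$$\nu=\lambda^{1-1/r}\leq\lambda/2,\qquad\uU=S_\nu U,\qquad W=\Pi_\nu U.$$
Then $W$ solves \eqref{lin} with $g=\Pi_\nu F(U)-dF(\uU)W$. By Proposition \ref{analytic},
$$|W|_{H^4}+|g|_{H^2}\lesssim\nu^{4-r}\leq\lambda^{5-r}.$$
Next we write
$$\Pi_\lambda g=\Pi_\lambda F(\uU)+\Pi_\lambda\big(F(\uU+W)-F(\uU)-dF(\uU)W\big).$$
Proposition \ref{sep} with $m=2r^2$, and Taylor's formula, give $|\Pi_\lambda g|_{H^2}\lesssim\lambda^{10-2r}\leq\lambda^{-r-5}$. Finally $|W(0)|_{H^1}\lesssim\nu^{1-N}\leq\lambda^{-r-4}$. Lemma \ref{linear}(2) now yields
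\begin{equation}\label{ultra}
\sup_I|\Pi_{C_1\lambda}U|_{H^{-1}}\lesssim\lambda^{-r-4}\qquad\text{for all }\lambda\geq\lambda_2.
\end{equation}

\noindent\textit{- Synthesis.} We use \eqref{cons} for $|\xi|\leq2\lambda_0$, then \eqref{tail} for $2\lambda_0\leq|\xi|\leq2C_1\lambda_2$, and \eqref{ultra} on the dyadic shells beyond. This gives
$$\sup_I\|U\|_{r+1}\lesssim\lambda_0^{s'}\alpha+\lambda_2^{s'+1}\alpha^{2M-7}+\lambda_2^{-2}\lesssim\alpha^{1-\delta/8},$$
by the choice of $\kappa_0$ and $M$. In particular $\sup_I\|U\|_{r+1}\leq\eta$ for small $\alpha$. A finite induction on $r$ proves the first bound in \eqref{better}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After the rescaling \eqref{scaling}, the datum satisfies $\|U(0)\|_N\leq R\alpha$. Both inequalities in \eqref{boot} are then strict at $t=0$. Let $t^*$ be the supremum of the times $t_1\leq T$ such that a solution in $C([0,t_1];E^s)$ exists and satisfies \eqref{boot}. Theorem \ref{local} shows that $t^*>0$.

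By Proposition \ref{key}, $\|U(t)\|_{s'}\leq c$ for all $t<t^*$. We apply Theorem \ref{local} from a time larger than $t^*-t_0$, and so extend the solution beyond $t^*$. By \eqref{better} and continuity, the inequalities \eqref{boot} are strict at $t^*$, and they persist a little longer. Hence $t^*=T$, and $\|U\|_s\leq\alpha^{1-\delta/4}$ on $[0,T]$. The size of $t_0$ has played no role. Undoing the rescaling gives the theorem; the lower bound for $T_{\eps,\mu}$ follows from $\alpha\geq\eps$.
\end{proof}

\subsection{Shallow Water regime}\label{shallow}
Since the constants do not involve the horizontal scale of the bottom, Theorem \ref{main} applies when $\eps$ and $\mu$ tend to zero together.

\begin{corollary}
Let $p>d/4$, and let the data and the bottom be as in Theorem \ref{main}. There is $\eps_0>0$, independent of $\mu$ and $\beta$, such that for $\eps\leq\min(\eps_0,\mu^p)$ the solution exists up to the time $\eps^{-2+\frac{d+1}{2p}+\delta}$.
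\end{corollary}

\begin{proof}
We have $\mu\geq\eps^{1/p}$. Thus $\alpha\leq\eps^{1-d/(4p)}$ is small, and $\mu^{(d+1)/2}\geq\eps^{(d+1)/(2p)}$.
\end{proof}

For $p>(d+1)/2$ and $\delta$ small, this time exceeds $1/\eps$ by a power of $\eps$. In the slow time $\eps t$ used in \cite{MG}, the lifespan therefore tends to infinity. For $d=1$, the threshold $p=1$ is the Boussinesq scaling $\eps=\mu$. There we obtain the time $\eps^{-1+\delta}$. It is slightly shorter than that of \cite{MG,FM}, but it is uniform over all bottoms with given extreme depths.

Some degeneracy as $\mu\to0$ is to be expected. The limit system is the Shallow Water system, which has no dispersion, and whose solutions may break in a time of order $1/\eps$.

\appendix
\section{The Dirichlet Neumann Operator}
We prove here the properties of $G$ used above. The constants depend on $\sigma$, $h_{\min}$, $h_{\max}$ and on the indices of regularity. They do not otherwise depend on $h$, except through $K$ in Lemma \ref{current} and Proposition \ref{drift}.

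For $r,m\geq0$ and $\nu\geq1$, let $\varpi(\xi)=\langle\xi\rangle^r\langle\xi/\nu\rangle^m$. If $r\geq2$, Peetre's inequality shows that $|\varpi(D)\cdot|_2$ is an algebra norm, uniformly in $\nu$.

\begin{lemma}\label{ell}
Let $\mathbf g$ and $\nxz\phi$ belong to $L^2(\Omega)$. Assume that $\int_\Omega(\nxz\phi+\mathbf g)\cdot\nxz\varphi=0$ for all $\varphi\in H^1(\Omega)$, or else that $\phi_{|z=0}=0$ and that this identity holds whenever $\varphi_{|z=0}=0$. Then, uniformly in $\nu$,
$$\|\varpi(D)\nxz\phi\|_{L^2(\cS_{1/2})}\lesssim\|\varpi(D)\mathbf g\|_{L^2(\cS_1)}+\|\nxz\phi\|_{L^2(\Omega)}.$$
\end{lemma}

\begin{proof}
Take the Fourier transform in $x$ in the flat strip $\cS_1$. For $|\xi|\geq1$, test the equation with $\chi_1(z)^2\hat\phi(\xi,z)$, where $\chi_1$ vanishes near $z=-h_{\min}$. We obtain
$$\|\chi_1\widehat{\nxz\phi}(\xi)\|_{L^2_z}\lesssim\|\hat{\mathbf g}(\xi)\|_{L^2_z}+|\xi|^{-1}\|\chi_1'\widehat{\nxz\phi}(\xi)\|_{L^2_z}.$$
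We iterate this at least $r+m$ times with nested cutoffs, multiply by $\varpi(\xi)\leq\langle\xi\rangle^{r+m}$, and take the $L^2$ norm in $\xi$.
\end{proof}

\begin{proposition}\label{analytic}
Let $r\geq2$ and $m\geq0$. There are $c,C>0$, independent of $\nu\geq1$, such that $F$ extends holomorphically to the ball $\|\langle D/\nu\rangle^mU\|_{r+2}<c$, and satisfies $|\langle D/\nu\rangle^mF(U)|_{H^r}\leq C$ there. The same holds for $w$ and $V$. By Cauchy's formula, the differentials of these maps are bounded on the ball of radius $c/2$.
\end{proposition}

\begin{proof}
Take $\varpi=\langle\xi\rangle^{r+1}\langle\xi/\nu\rangle^m$, and give vector fields the norm $\|\cdot\|_{L^2(\Omega)}+\|\varpi(D)\cdot\|_{L^2(\cS_{1/2})}$. Let $\mathcal L:\mathbf g\mapsto\nxz\phi$ be the solution operator of the second problem in Lemma \ref{ell}. It is a contraction on $L^2(\Omega)$. With $\mathbf g_0=(\nabla\psi,0)$, the problem \eqref{var} reads
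$$\nxz\phi=\mathbf g_0+\mathcal L\mathbf g_0+\mathcal L(Q\nxz\phi).$$
The matrix $Q$ is supported in $\overline{\cS_{1/2}}$. It is a holomorphic function of $\zeta$, and $\sup_z|\varpi(D)Q|_2\lesssim c$. By Lemma \ref{ell} and the algebra property, this equation is solved by a Neumann series. The solution is holomorphic in $U$, and its norm is $\lesssim|\varpi(D)\nabla\psi|_2$.

Write $(\mathbf j,j_z)=(1+Q)\nxz\phi$. Testing \eqref{var} with $\vartheta(z)\varphi(x)$ gives $G\psi=\int(\vartheta'j_z-\vartheta\nabla\cdot\mathbf j)\,dz$. This proves the statement for $G\psi$. The other terms are handled by the algebra property.
\end{proof}

\begin{proposition}\label{sep}
Let $m\geq0$ and $\lambda\geq\nu\geq1$. Let $\uU$ be real, with spectrum in $|\xi|\leq2\nu$, and with $\|\uU\|_4$ small in terms of $m$. Let $W\in H^4$ have its spectrum in $|\xi|\geq\lambda$. Then
$$|\Pi_\lambda F(\uU)|_{H^2}\lesssim(\nu/\lambda)^m,\qquad|S_\nu\,dF(\uU)W|_{H^2}\lesssim\nu^6(\nu/\lambda)^m|W|_2.$$
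\end{proposition}

\begin{proof}
We have $\|\langle D/\nu\rangle^m\uU\|_4\lesssim\|\uU\|_4$, so Proposition \ref{analytic} with $r=2$ gives the first bound. It also gives $|\langle D/\nu\rangle^mdF(\uU)S_\nu Y|_2\lesssim\nu^4|Y|_2$ for all $Y\in L^2$. The Hessian of $\mathcal H$ is symmetric, so that $dF^*=\mathbb J\,dF\,\mathbb J$. The second bound follows by duality.
\end{proof}

\begin{proposition}\label{pdo}
(1) For every $m$, the operator $G_0-|D|$ is bounded from $H^{-m}$ to $H^m$, and $|(G_0-|D|)\psi|_{H^m}\lesssim|\nabla\psi|_2$.

(2) For every $m$ there is $n$ such that, if $\zeta$ is smooth and small in $W^{n,\infty}$, then $G[\zeta]-\cG$ is uniformly bounded from $H^{-m}$ to $H^m$. Here $\cG\in\Op(\mathfrak g)+\Psi^0$ is the symmetric part of an operator whose symbol is a smooth function of $\xi$ and of finitely many derivatives of $\zeta$.
\end{proposition}

\begin{proof}
By duality and interpolation, a symmetric operator which maps $H^1$ to $H^{2m+1}$ also maps $H^{-m}$ to $H^m$. We use this remark twice.

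(1) In $\cS_1$, the function $y=(\partial_z-|\xi|)\hat\phi$ solves $\partial_zy=-|\xi|y$. Hence the Fourier transform of $(G_0-|D|)\psi$ is $y(\xi,0)=e^{|\xi|z}y(\xi,z)$. Averaging over $-h_{\min}<z<-h_{\min}/2$ gives the second bound. The first follows from the remark.

(2) We use Calder\'on's factorization; see \cite{AM} for the recursive formulas for the symbols. Let $k=4m+4$. In the variables $(x,z-\zeta(x))$, the Laplacian equals $(1+|\nabla\zeta|^2)(\partial_z-A_-)(\partial_z-A_+)$, modulo a tangential operator of order $-k$. The operators $A_\pm\in\Psi^1$ have principal symbols $(i\nabla\zeta\cdot\xi\pm\mathfrak g)/(1+|\nabla\zeta|^2)$.

In the layer of thickness $h_{\min}/2$ below the surface, the $H^1$ norm of $\Phi$ is $\lesssim|\psi|_{H^1}$, and $(\partial_z-A_+)\Phi$ solves a forward parabolic equation with a source in $L^2_zH^{k}$. Its trace at the surface is thus bounded in $H^k$ by $C|\psi|_{H^1}$. Therefore $G=\cG_1+\mathcal R_1$, where $\cG_1=(1+|\nabla\zeta|^2)A_+-\nabla\zeta\cdot\nabla$ and $\mathcal R_1$ maps $H^1$ to $H^k$.

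As $G$ is symmetric, $\cG_1-\cG_1^*=\mathcal R_1^*-\mathcal R_1$ has norm $O(\lambda^{1-k})$ between dyadic blocks of frequencies comparable to $\lambda$. Between blocks of non-comparable frequencies its norm decays rapidly, since it is a pseudo-differential operator. It thus maps $H^{-2m-1}$ to $H^{2m+1}$. We set $\cG=(\cG_1+\cG_1^*)/2$ and apply the remark to $G-\cG$.
\end{proof}

The last two results are used only when $\sigma=0$. If $d=2$, they assume \eqref{slope}, that is, $|\nabla h|_2\leq K$ or $h_{\max}\leq2h_{\min}$.

\begin{lemma}\label{current}
Assume that $\nxz\Phi\in L^2(\Omega)$ and that $\int_\Omega\nxz\Phi\cdot\nxz\varphi=(f,\varphi_{|z=0})_2$ for all $\varphi\in H^1(\Omega)$. Then
$$|\nabla\Phi(\cdot,0)|_{W^{k,\infty}}\lesssim|f|_{H^{k+3}}+|f|_2^{1/2}\|\nxz\Phi\|_{L^2(\Omega)}^{1/2}.$$
\end{lemma}

\begin{proof}
Let $d=1$. The flux $q=\int_{-h}^0\partial_x\Phi\,dz$ satisfies $q'=-f$, so that $|q|_\infty^2\lesssim|f|_2\|\nxz\Phi\|_{L^2(\Omega)}$. The stream function $\int_{-h}^z\partial_x\Phi$ belongs to $H^1(\Omega)$ and is harmonic. It vanishes at the bottom and equals $q$ at the top. By the maximum principle it is bounded by $|q|_\infty$. Schauder estimates near the flat top give the result.

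Let $d=2$, and fix $x_0\in\R^2$. Let $B_r$ be the disc of centre $x_0$ and radius $r$. Let $e(r)$ be the integral of $|\nxz\Phi|^2$ over the part of $\Omega$ below $B_r$, and let $\mathcal C_r$ be the part of $\Omega$ below $\partial B_r$. For almost every $r$ and every constant $c$,
\begin{equation}\label{green}
e(r)=\int_{\mathcal C_r}(\Phi-c)\partial_r\Phi+\int_{B_r}(\Phi(\cdot,0)-c)f,\qquad e'(r)=\int_{\mathcal C_r}|\nxz\Phi|^2.
\end{equation}
Let $h_-$ and $h_+$ be the extreme values of $h$ on $\partial B_r$. Call $r$ good if $h_+\leq2h_-$, and bad otherwise. If $h_{\max}\leq2h_{\min}$, every radius is good. In the other case of \eqref{slope}, a bad radius satisfies $h_{\min}^2\leq(h_+-h_-)^2\leq2\pi r\int_{\partial B_r}|\nabla h|^2$. In both cases,
\begin{equation}\label{bad}
\int_{\rm bad}\frac{dr}r\leq2\pi K^2/h_{\min}^2.
\end{equation}

Let $r\geq r_0=2h_{\max}$ be good. Let $\bar\Phi$ be the vertical mean of $\Phi$ over $(-h_-,0)$, and take for $c$ the mean of $\bar\Phi$ on $\partial B_r$. Denote by $\partial_\tau$ the derivative along the circle. The Poincar\'e and Wirtinger inequalities give, in $L^2(\mathcal C_r)$,
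$$\|\Phi-c\|\leq\|\Phi-\bar\Phi\|+\|\bar\Phi-c\|\leq h_{\max}\|\partial_z\Phi\|+\sqrt2\,r\|\partial_\tau\Phi\|\leq\tfrac32r\|(\partial_z\Phi,\partial_\tau\Phi)\|.$$
The first integral in \eqref{green} is therefore at most $\frac34re'$.

Let $c'$ be the mean of $\Phi$ on $\partial B_r\times(-h_{\min},0)$. Then $|c-c'|\lesssim(e'/r)^{1/2}$. The Poincar\'e and trace inequalities in the flat strip give $|\Phi(\cdot,0)-c'|_{L^2(B_r)}\lesssim re^{1/2}$. The second integral in \eqref{green} is therefore at most
$$C|f|_2\big(re^{1/2}+(re')^{1/2}\big)\leq\tfrac18e+\tfrac18re'+C'r^2|f|_2^2.$$
We conclude that $e\leq re'+Cr^2|f|_2^2$, that is, $(e/r)'\geq-C|f|_2^2$, for good $r\geq r_0$. For bad $r$ we simply use $(e/r)'\geq-r^{-1}(e/r)$. By \eqref{bad} and Gronwall's lemma,
$$e(r_0)\lesssim r^{-1}\|\nxz\Phi\|_{L^2(\Omega)}^2+r|f|_2^2\qquad\text{for all }r\geq r_0.$$
Optimizing in $r$ gives $e(r_0)\lesssim|f|_2\|\nxz\Phi\|_{L^2(\Omega)}+|f|_2^2$. The local estimates for the Neumann problem near $(x_0,0)$ conclude the proof.
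\end{proof}

\begin{proposition}\label{drift}
Let $U=(\zeta,\psi)$ solve \eqref{eq} on an interval $[t',t]$ of length $\tau$, with $\|U\|_{k+4}\leq\eta$ and $\eta$ small. Then
$$\Big|\int_{t'}^t\nabla\psi\Big|_{W^{k,\infty}}\lesssim\eta+\eta\tau^{1/2}+\eta^2\tau.$$
\end{proposition}

\begin{proof}
Let $\nxz\phi_1$ be the orthogonal projection of $Q\nxz\phi$ on the gradients in $L^2(\Omega)$. Lemma \ref{ell}, the trace theorem and the proof of Proposition \ref{analytic} give
$$\|\nxz\phi_1\|_{L^2(\Omega)}+|\nabla\phi_1(\cdot,0)|_{H^{k+2}}\lesssim\|\langle D\rangle^{k+3}(Q\nxz\phi)\|_{L^2(\cS_{1/2})}\lesssim\eta^2.$$
By \eqref{var} and the equation $\partial_t\zeta=G\psi$, the function $\Phi=\int_{t'}^t(\phi+\phi_1)$ satisfies the assumption of Lemma \ref{current} with $f=\zeta(t)-\zeta(t')$. We have $|f|_{H^{k+3}}\leq2\eta$ and $\|\nxz\Phi\|_{L^2(\Omega)}\lesssim\eta\tau$. Since $\nabla\Phi(\cdot,0)$ differs from $\int_{t'}^t\nabla\psi$ by $O(\eta^2\tau)$ in $W^{k,\infty}$, the result follows.
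\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, On the water-wave equations with surface tension, \emph{Duke Math. J.} 158 (2011).
\bibitem{AM} T. Alazard, G. M\'etivier, Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves, \emph{Comm. Partial Differential Equations} 34 (2009).
\bibitem{AL} B. Alvarez-Samaniego, D. Lannes, Large time existence for 3D water-waves and asymptotics, \emph{Invent. Math.} 171 (2008).
\bibitem{BM} D. Bresch, G. M\'etivier, Anelastic limits for Euler-type systems, \emph{Appl. Math. Res. Express} (2010).
\bibitem{CG} R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{CS} W. Craig, C. Sulem, Numerical simulation of gravity waves, \emph{J. Comput. Phys.} 108 (1993).
\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves, arXiv:2604.20968.
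\bibitem{FM} T. Fradin, B. Melinand, Large-time existence for the gravity water waves equations, arXiv:2611.32994.
\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim, D. Tataru, Finite depth gravity water waves in holomorphic coordinates, \emph{Ann. PDE} 3 (2017).
\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{HuIT} J. Hunter, M. Ifrim, D. Tataru, Two dimensional water waves in holomorphic coordinates, \emph{Comm. Math. Phys.} 346 (2016).
\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, Rough global solutions for 3D gravity waves with nonlocalized data, arXiv:2611.36584.
\bibitem{IT1} M. Ifrim, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, arXiv:2205.12212.
\bibitem{IT4} M. Ifrim, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations, arXiv:2410.10052.
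\bibitem{IP} A. Ionescu, F. Pusateri, Long-time existence for multi-dimensional periodic water waves, \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).
\bibitem{L} D. Lannes, \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}, Math. Surveys Monogr. 188, AMS, 2013.
\bibitem{MG} B. M\'esognon-Gireau, The Cauchy problem on large time for the Water Waves equations with large topography variations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 89--118.
\bibitem{PS} L. Piccinini, S. Spagnolo, On the H\"older continuity of solutions of second order elliptic equations in two variables, \emph{Ann. Scuola Norm. Sup. Pisa} 26 (1972).
\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
\bibitem{T} M. Taylor, Reflection of singularities of solutions to systems of differential equations, \emph{Comm. Pure Appl. Math.} 28 (1975).
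\bibitem{W} X. Wang, Global regularity for the 3D finite depth capillary water waves, arXiv:1611.05472.
\bibitem{Z} V. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, \emph{J. Appl. Mech. Tech. Phys.} 9 (1968).
\bibitem{Zh} F. Zheng, Long-term regularity of 3D gravity water waves, arXiv:1910.01912.
\end{thebibliography}
\end{document}
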